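# Connected minimal hypersurfaces in prescribed homology classes, for every metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed Riemannian manifold of dimension 3 to 7. We prove that every nonzero mod 2 homology class of codimension one contains infinitely many connected, one-sided, embedded minimal hypersurfaces. Each of them meets every closed embedded minimal hypersurface of $M$. In dimension three we show that every class, including zero, contains connected embedded minimal surfaces of arbitrarily large area, genus and Morse index. No genericity or curvature assumption is made.

## 1. Introduction

Throughout, $(M^{n+1},g)$ is a closed connected smooth Riemannian manifold with $3\le n+1\le7$. Homology has $\mathbb Z_2$ coefficients. Minimal hypersurfaces are smooth, closed and embedded. We call a connected minimal hypersurface **Frankel** if it meets every minimal hypersurface of $M$.

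### Previous results

Song [So1], building on Marques–Neves [MN], proved Yau's conjecture that $M$ contains infinitely many minimal hypersurfaces. His proof gives no control of their homology class or size. Two problems remained.

*Homology.* X. Li and T. Wang [LW, Questions 1.11 and 1.12] ask whether a given class $\alpha\in H_n(M)$ contains infinitely many **connected** minimal hypersurfaces. They single out the case of one-sided surfaces in lens spaces. T. Wang [Wa] settled that case under positive Ricci curvature. For bumpy metrics he obtained infinitely many, possibly disconnected, representatives of each class. For arbitrary metrics, [LW] proves a dichotomy: either there are infinitely many connected one-sided minimal hypersurfaces, or every class has infinitely many possibly disconnected representatives.

*Size.* For bumpy metrics there are connected minimal hypersurfaces of large area and index, by Chodosh–Mantoulidis [CM], Zhou [Zh] and Y. Li [Li]. For arbitrary metrics, Stevens–Sun [StS] proved that either areas are unbounded or there is a Cantor-like family of stable minimal hypersurfaces.

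### New results

**Theorem A.** *Let $0\ne\alpha\in H_n(M)$. Then $\alpha$ contains infinitely many one-sided Frankel hypersurfaces. If $H_n(M)=0$, the class $\alpha=0$ contains infinitely many Frankel hypersurfaces.*

**Theorem B.** *Let $\dim M=3$ and let $\alpha\in H_2(M)$ be any class. There is $C$ such that, for every large integer $p$, the class $\alpha$ contains a Frankel surface $\Sigma_p$ with*
$$C^{-1}p^{1/3}\le|\Sigma_p|\le Cp^{1/3},\qquad \operatorname{ind}\Sigma_p\le p\le\operatorname{ind}\Sigma_p+\operatorname{nul}\Sigma_p .$$
*Moreover $b_1(\Sigma_p)\ge p/C$ and $\operatorname{ind}\Sigma_p\ge p^{2/3}/C$.*

Thus the question of Li and Wang has a positive answer for all classes in dimension three, and for all nonzero classes in dimensions up to seven. Theorem B also removes the alternative of Stevens–Sun in dimension three.

In higher dimensions we obtain large area conditionally, from the Allen–Cahn multiplicity one property (MO) stated in §2.

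**Theorem C.** *If* (MO) *holds for all metrics on $M$, the hypersurfaces in Theorem A have unbounded area.*

Property (MO) is a theorem of [CM] in dimension three. The recent preprints [FS, LLW] extend the multiplicity one theory of [CM] to dimensions four to seven. Theorems A and B do not use them. We do not settle the class $\alpha=0$ when $\dim M\ge4$ and $H_n(M)\neq0$.

### Method

We start from the idea of Li–Wang–Yao [LWY]: a one-sided hypersurface is the interface of an *antisymmetric* object on a double cover, and Lusternik–Schnirelmann theory can be run on such objects. We use antisymmetric Allen–Cahn phase fields.

The obstacle, already visible in [LWY], is that min-max may return a disconnected hypersurface, with all the homology carried by one fixed component. A disconnected minimal hypersurface fails to cross some stable one, and mean curvature flow preserves this property. We use this to build a flow-invariant set, the *trap*, containing all unwanted critical points.

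Below area $A$ the trap has cohomological index $O(A^{1+n/3})$, while the whole sublevel set has index at least $cA^{n+1}$. Min-max relative to the trap therefore produces many critical points outside it. A related use of barriers, for one fixed concave domain, is due to Montezuma [Mo].

## 2. Setting and quoted results

For a connected minimal hypersurface $S$, let $\hat S=S$ if $S$ is two-sided, and let $\hat S$ be its two-sided double cover otherwise. Graphs over $\hat S$ are taken in the tube $\hat S\times(-r,r)$, which maps to $M$ by the normal exponential map.

A **minimal cycle** is a nonzero varifold $V=\sum m_j\Sigma_j$, where the $\Sigma_j$ are disjoint connected minimal hypersurfaces and the $m_j$ are positive integers. Its class is $\sum m_j[\Sigma_j]$ and its index is $\sum\operatorname{ind}\Sigma_j$.

**(Q1) Compactness** [Sh]. Let $g_i\to g$ smoothly. A sequence of $g_i$-minimal cycles of bounded mass and index subconverges to a $g$-minimal cycle. The supports converge in the Hausdorff sense, and smoothly with multiplicity away from finitely many points. In particular the class is preserved. If the supports converge to a component $\Sigma$ with one sheet, the convergence there is smooth. If there are several sheets, $\hat\Sigma$ is stable.

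**(Q2) Maximum principle** [Wh1, Theorem 4]. Suppose a stationary integral $n$-varifold lies on one side of a connected two-sided minimal hypersurface $S$. Then it is the sum of a multiple of $S$ and a varifold whose support is disjoint from $S$.

**(Q3) Brakke flows** [Il2, HW]. All Brakke flows $(\mu_t)_{t\geq 0}$ below are integral. Write $K_t\supset\operatorname{spt}\mu_t$ for the time-$t$ slice of the spacetime support. There is $\Lambda=\Lambda(g)\geq 0$ such that, for every smooth mean curvature flow $N_t$ of closed hypersurfaces,
$$\operatorname{dist}(K_t,N_t)\ge e^{-\Lambda(t-s)}\operatorname{dist}(\operatorname{spt}\mu_s,N_s)\qquad(t>s).$$
Brakke flows $\mu^i$ of bounded mass, for metrics $g_i\to g$, subconverge at every time to a Brakke flow $\mu$. For $t>0$, limit points of $\operatorname{spt}\mu^i_t$ lie in $K_t$.

### Antisymmetric phase fields

Let $\tilde M\to M$ be the double cover classified by the Poincaré dual of $\alpha$, and let $L$ be the associated flat real line bundle. Sections of $L$ are odd functions on $\tilde M$. If $\alpha=0$, they are just functions on $M$. Put $\mathcal X=H^1(M;L)$.

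Let $W$ be smooth and even, equal to $(1-t^2)^2/4$ on $[-2,2]$, with $W'>0$ on $(1,\infty)$, and quadratic at infinity. For $u\in\mathcal X$ and $\varepsilon>0$ set
$$\mu_u=\frac1\sigma\Big(\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon\Big)\,d\mathrm{vol},\qquad E(u)=\mu_u(M),\qquad \sigma=\int_{-1}^1\sqrt{2W}.$$
The functional $E$ is even and $C^2$. It satisfies the Palais–Smale condition and has Fredholm Hessians. Its critical points satisfy $|u|\le1$.

In (Q4)–(Q7), $\varepsilon_i\to0$, the energies are bounded, and we pass to subsequences.

**(Q4)** (Modica–Mortola; see [Md].) Sections $u_i$ converge in $L^1$ to a section of unit length. Its jump set $J$ satisfies $\mathcal H^n(J\cap U)\le\liminf\mu_{u_i}(U)$ for every open $U$.

**(Q5)** ([Il1, To]; see [CG, §2.1] for this form.) If $|u_i|\le1$ and $\partial_tu_i=\Delta u_i-\varepsilon_i^{-2}W'(u_i)$, then $\mu_{u_i(t)}\to\mu_t$ for all $t\ge0$, where $\mu_t$ is a Brakke flow.

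**(Q6)** [HT, TW, Gu, Ga]. Let $u_i$ be critical points of index at most $p$, with energies bounded away from zero. Then $\mu_{u_i}$ converges to a minimal cycle $V=\sum m_j\Sigma_j$ of index at most $p$. The limit section changes sign across $\Sigma_j$ exactly when $m_j$ is odd, so $V$ has class $\alpha$.

Property **(MO)** is the assertion that, in (Q6), $m_j\ge2$ implies that $\hat\Sigma_j$ is stable.

**(Q7)** [CM, Theorems 4.1 and 5.11]. In dimension three (MO) holds. If $V=\Sigma$ has multiplicity one, then $\operatorname{ind}u_i+\operatorname{nul}u_i\le\operatorname{ind}\Sigma+\operatorname{nul}\Sigma$ for large $i$.

The sources state these results for functions, and they carry over to sections as follows. (Q4) and (Q5) apply directly on $\tilde M$. The regularity and multiplicity statements use the index bound only to obtain stability in small balls and annuli, where $L$ is trivial. The two index inequalities compare variations of $u_i$ with normal fields on the limit, by constructions that commute with the deck involution.

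### Cohomological index

For an open symmetric set $Y\subset\mathcal X\setminus\{0\}$, let $\xi\in H^1(Y/\pm;\mathbb Z_2)$ be the class of the double cover. Let $\operatorname{Ind}Y$ be the least $q\geq 0$ with $\xi^q=0$. This index is monotone under odd maps and subadditive under unions. It is at most $q$ if $Y$ has an odd map to $\mathbb R^q\setminus\{0\}$.

By (Q4) and the relative isoperimetric inequality, the following holds for a fixed ball $D$ of small radius $r$, bounded energy, and small $\varepsilon$:
$$\int_Du=0\quad\Longrightarrow\quad\mu_u(D)\ge cr^n.\tag{1}$$

**Lemma 2.1.** *There are $c,C>0$ such that, for each $q\ge1$ and all small $\varepsilon$,*
$$\operatorname{Ind}\{E<cq^{1/(n+1)}\}\le q<\operatorname{Ind}\{E<Cq^{1/(n+1)}\}.$$

*Proof.* For the first inequality take $q$ disjoint balls $D_j$ of radius comparable to $q^{-1/(n+1)}$. By (1), the odd map $u\mapsto(\int_{D_j}u)_j$ does not vanish on the sublevel set.

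For functions, the second inequality is the Gromov–Guth type bound of Gaspar–Guaraco [GG]. In general, fix a transverse section of $L$. Let $d$ be the signed distance to its zero set, viewed as a section, and put $v=\tanh(d/\sqrt2\varepsilon)$. Then $E(v)\le C$. Let $\Pi$ denote truncation to $[-1,1]$. The odd map $u\mapsto v\,\Pi u$ sends functions to sections and satisfies $E(v\,\Pi u)\le2E(u)+2E(v)$. ∎

## 3. Stable hypersurfaces and barriers

Following [So1], call a connected minimal hypersurface $S$ **expanding** if a neighbourhood of $\hat S$ is foliated by $\hat S$ and graphs whose mean curvature vectors point strictly away from $\hat S$. If $\hat S$ is unstable, multiples of the first eigenfunction show that $S$ is expanding.

On the other hand, $S$ is not expanding in either of these cases:

- **(i)** $\hat S$ is a limit of graphs lying strictly on one side of it, with mean curvature vectors pointing weakly towards it.
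- **(ii)** $\hat S$ minimizes area among nearby graphs on one side.

Case (i) follows from the maximum principle and case (ii) from the first variation formula.

Suppose $\hat S$ is stable, with first eigenvalue $\lambda_1\ge0$ and $L^2$-normalized eigenfunction $\phi>0$. The Jacobi operator is invertible on $\phi^\perp$. The implicit function theorem therefore gives a **canonical foliation** by graphs $f_z$, for $|z|$ small, with
$$\int f_z\phi=z,\qquad \vec H=-h(z)\,\phi\,\nu,\qquad h(0)=0,\quad h'(0)=\lambda_1.\tag{2}$$
Here $\nu$ points towards increasing $z$. Every minimal graph that is small in $C^{2,\beta}$ is a leaf. Leaves with $z\ne0$ embed in $M$.

By [ScS], a sequence $S_i$ with $\hat S_i$ stable and of bounded area subconverges smoothly, possibly with multiplicity, to some $S$ with $\hat S$ stable. The preimage of $S_i$ in the tube is a union of ordered minimal graphs. So $S_i$ is the image of a leaf for large $i$. This has three consequences.

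- If $S_i\neq S$ for all $i$, then $S$ is not expanding, by (i). Hence **only finitely many expanding $S$ with $\hat S$ stable lie below a given area.**
- Limits of non-expanding hypersurfaces of bounded area are non-expanding.
- The values $|\hat S|$, for $\hat S$ stable, form a null set. Indeed, they are locally critical values of the area of the leaves, so Sard's theorem applies.

Fix $A\ge1$, and choose $B\in(2A,3A)$ outside this null set. Define
$$\mathcal T=\{S:\ S\text{ is not expanding and }|\hat S|<B\}.$$
Every sequence in $\mathcal T$ subconverges, as graphs, to an element of $\mathcal T$.

Call a closed hypersurface $N$ **$k$-flat** if there is $x\in N$ such that $|\mathrm{II}|\le k$ on $N\cap B_{1/k}(x)$.

**Lemma 3.1.** *Every $S\in\mathcal T$ is $CA^{1/3}$-flat, where $C$ is independent of $A$ and locally uniform in $g$.*

*Proof.* The iteration below follows Bellettini [Be]. Work on $\hat S$ and put $v=|\mathrm{II}|$. Stability and the Simons inequality of [SSY] give
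$$\int(v^2-C)f^2\le\int|\nabla f|^2,\qquad v\Delta v+v^4+C(1+v^2)\ge c|\nabla v|^2.\tag{3}$$
Integrate the second inequality and use the first with $f=v$. This gives $\int v^4\le C|\hat S|$, and hence $\int v^3\le C|\hat S|$.

By monotonicity, $|\hat S\cap B_r|\le CAr^n$. So by Fubini's theorem, for each $k\geq1$ there is $x\in S$ with $\int_{B_{2/k}(x)}v^3\le CAk^{-n}$. Rescale the metric by $k^2$. Then (3) still holds, and
$$\int_{B_2(x)}v^3\le CAk^{-3}.$$
Since $n\le6$, the Michael–Simon inequality gives $\|f\|_{L^3}^2\le C\int(|\nabla f|^2+f^2)$.

Let $\kappa\in[1,2]$ and $w=(v-\kappa)_+$, and let $\eta$ be a cutoff function. Multiply the Simons inequality by $\eta^2w/v$, integrate, and use stability with $f=\eta w$. The quartic terms combine to $wv^3-w^2v^2=\kappa wv^2$. Therefore
$$\int\eta^2\frac wv|\nabla v|^2\le C\int_{\{v>\kappa\}}(\eta^2+|\nabla\eta|^2)\,v^3.\tag{4}$$

Put $\kappa_j=2-2^{-j}$ and $\kappa_j'=(\kappa_j+\kappa_{j+1})/2$. Let $y_j$ be the integral of $v^3$ over $B_{1+2^{-j}}(x)\cap\{v>\kappa_j\}$. Apply (4) with $\kappa=\kappa_j$ and a cutoff between the $j$-th and $(j+1)$-th balls. On $\{v>\kappa_j'\}$ we have $w/v\ge2^{-j-3}$. On $\{v>\kappa_{j+1}\}$ we have $v\le 2^{j+3}(v-\kappa_j')$. The Sobolev inequality for $\eta(v-\kappa_j')_+$ now gives
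$$y_{j+1}\le C^{j+1}y_j^{3/2}.$$
If $k$ is a large multiple of $A^{1/3}$, then $y_0$ is small and $y_j\to0$. Thus $v\le2$ on $B_1(x)$. Scaling back proves the lemma. ∎

Let $k=CA^{1/3}$ be twice the value given by Lemma 3.1. A **barrier** is a smooth mean curvature flow $(N_t)_{t\ge0}$ of closed embedded $k$-flat hypersurfaces that converges as $t\to\infty$, as graphs, to an element of $\mathcal T$.

**Lemma 3.2.** *Let $S\in\mathcal T$ and let $U$ be a neighbourhood of $S$. There is a barrier with $N_0\subset U\setminus S$.*

*Proof.* Since $S$ is not expanding, after reversing $z$ if necessary there are arbitrarily small $z>0$ with $h(z)\ge0$. Graphs sufficiently $C^2$-close to $\hat S$ are $k$-flat and have area less than $B$.

Suppose first that $h\le0$ on some interval $(0,z_0)$. Take a small zero $z>0$ of $h$. Its leaf is minimal. It is not expanding, by (i) applied to the leaves below it. The static flow at this leaf is a barrier.

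Otherwise take a small $z>0$ with $h(z)>0$, and flow its leaf. The graph functions $\varphi_t$ decrease in $t$ and stay between $0$ and $f_z$. We check that they remain small in $C^{2,\beta}$.

Fix a small $\eta$. If $\|\varphi_j\|_{C^{2,\beta}}\le\eta$, the flow exists on $[j,j+1]$ with norm at most $C\eta$, and $\|\varphi_{j+1}\|_{C^4}\le C$. Interpolating with $\|\varphi_{j+1}\|_{C^0}\le Cz$ gives $\|\varphi_{j+1}\|_{C^{2,\beta}}\le\eta$ when $z$ is small. By induction the flow exists for all time, and it converges smoothly to a minimal leaf. That leaf is not expanding, by (i). ∎

## 4. The trap

Let $\mathcal D$ be the set of stationary integral $n$-varifolds $V$ of mass at most $A$ for which there is $S\in\mathcal T$ with $\operatorname{spt}V\setminus S$ closed. Informally, $V$ does not cross $S$.

**Lemma 4.1.** *Let $N_i$ be graphs converging to $\hat S$, with $S\in\mathcal T$. Let $V_i\to V$ be integral varifolds such that $\|\delta V_i\|(M)\to0$ and $\operatorname{spt}V_i\cap N_i=\emptyset$. Then $\operatorname{spt}V\setminus S$ is closed.*

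*Proof.* Pull $V_i$ back to the tube and split it into its parts above and below $N_i$. These have disjoint supports, so the first variation of each tends to zero. By Allard's compactness theorem they subconverge to stationary integral varifolds lying in the two closed half-tubes. Apply (Q2) to each. ∎

It follows that $\mathcal D$ is compact. Indeed, let $V_i\in\mathcal D$, with associated $S_i\to S$. The part of $V_i$ on $S_i$ subconverges to a multiple of $S$, and Lemma 4.1 applies to the remainder.

**Definition.** A finite family $\mathcal O$ of open subsets of $M$ is a **trap** for $(g,A)$ if there are an integer $T\geq1$ and $\delta_0>0$ with the following property. Whenever a Brakke flow has $\mu_0(M)\le A$ and $\mu_0(O)\le\delta_0$ for some $O\in\mathcal O$, it has $\mu_T(\overline{O'})=0$ for some $O'\in\mathcal O$.

One may replace $T$ by any multiple. Hence the union of two traps is a trap.

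**Proposition 4.2.** *There is a finite family $\mathcal O=\mathcal O(g,A)$ such that:*

- **(a)** *$\mathcal O$ is a trap for $(g',A)$, for every $g'$ in a $C^\infty$-neighbourhood of $g$;*
- **(b)** *every $O\in\mathcal O$ contains a $k$-flat hypersurface;*
- **(c)** *if a $g$-minimal cycle of mass at most $A$ meets $\overline O$ for every $O\in\mathcal O$, then it equals $m\Sigma$, where $\Sigma$ is Frankel, expanding, and either one-sided or separating.*

*Proof.* If $\mathcal T=\emptyset$, take $\mathcal O=\emptyset$ and go to Step 4.

By Lemma 3.2, each $V\in\mathcal D$ is disjoint from the initial slice of some barrier. Supports of stationary integral varifolds vary continuously, and $\mathcal D$ is compact. So there are finitely many barriers $N^j$ and $r>0$ such that each $V\in\mathcal D$ satisfies $\operatorname{dist}(\operatorname{spt}V,N^j_0)>2r$ for some $j$.

Call a $g$-Brakke flow of mass at most $A$ *admissible* if $\operatorname{spt}\mu_0$ misses some slice $N^j_\tau$, $\tau\geq0$.

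**Step 1.** *There is an integer $T$ such that every admissible flow satisfies $\operatorname{dist}(\operatorname{spt}\mu_t,N_0^{j})>r$ for some $j$ and some $t\in[1,T-1]$.*

Otherwise there are admissible flows $\mu^i$ with no such time in $[1,2i]$. We may assume that $\operatorname{spt}\mu_0^i$ misses $N^j_{\tau_i}$ for one fixed $j$. Choose $[t_i,t_i+1]\subset[i,2i]$ on which the mass drops by at most $A/i$.

The translated flows subconverge on $[0,1]$ to a Brakke flow of constant mass. Such a flow is a fixed stationary integral varifold $V$. By Fatou's lemma there is $t\in(0,1)$ such that, along a subsequence, $\mu^i_{t_i+t}$ is integral and $\int|H|^2\,d\mu^i_{t_i+t}\to0$.

By (Q3) these varifolds miss $N^j_{\tau_i+t_i+t}$, and these slices converge to an element of $\mathcal T$. Lemma 4.1 gives $V\in\mathcal D$. So $\operatorname{spt}V$ is at distance more than $2r$ from some $N_0^{j'}$. By (Q3), $\operatorname{spt}\mu^i_{t_i+t}$ is eventually at distance more than $r$ from it, a contradiction.

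**Step 2: definition of $\mathcal O$.** Put $\rho=re^{-\Lambda T}/4$. By Step 1 and (Q3), the set $K_T$ of an admissible flow is at distance at least $4\rho$ from some slice $N^j_\tau$ with $\tau\le T$. Choose finitely many of these slices that are $\rho$-dense among them in Hausdorff distance. Let $\mathcal O$ consist of their open $\rho$-neighbourhoods. Then (b) holds, and
$$\text{every admissible flow has }K_T\cap\overline{O}=\emptyset\text{ for some }O\in\mathcal O.\tag{5}$$

**Step 3: proof of (a).** If (a) fails, there are $g_i\to g$ and $g_i$-flows $\mu^i$ of mass at most $A$ such that $\mu^i_0(O)\to0$ for some $O$, while $\operatorname{spt}\mu^i_T$ meets every $\overline{O'}$. A limit flow is admissible, and its $K_T$ meets every $\overline{O'}$. This contradicts (5).

**Step 4: proof of (c).** Let $V$ be as in (c). Elements of $\mathcal D$ are admissible static flows, so (5) shows that $V\notin\mathcal D$. In particular each component $\Sigma$ of $V$ is expanding.

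Suppose that $\operatorname{spt}V$ is disconnected, or that $\Sigma$ is two-sided and nonseparating. In these cases put $Z=\operatorname{spt}V$. If instead $\operatorname{spt}V=\Sigma$ misses a minimal hypersurface $\Gamma$, put $Z=\Sigma\cup\Gamma$. In each case, some component of $M\setminus Z$ has a metric completion $\Omega$ with at least two boundary components, one of which is a copy of $\hat\Sigma$.

That boundary component is nonzero in $H_n(\Omega)$. Minimize area in its class. Since $\partial\Omega$ is minimal, the minimizer is smooth, and each of its components is either a boundary component or a two-sided interior hypersurface. Its area is at most $|\hat\Sigma|\le2A<B$. By (ii), any component gives an $S\in\mathcal T$ that is either a component of $Z$ or disjoint from $Z$. Hence $V\in\mathcal D$, a contradiction. ∎

## 5. Min-max relative to a trap

In this section $\mathcal O$ is any trap for $(g,A)$ whose members each contain a $k$-flat hypersurface, with $k\leq CA^{1/3}$. The constants $c,C$ are independent of $A$ and $\mathcal O$, and locally uniform in $g$. We first take $\delta\le\delta_0$ small and then $\varepsilon$ small, both depending on all the other data. Define the open symmetric set
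$$\mathcal G=\{u\in\mathcal X:\ E(u)<A\text{ and }\mu_u(O)<\delta\text{ for some }O\in\mathcal O\}.$$

**Lemma 5.1.** $\operatorname{Ind}\mathcal G\le CA^{1+n/3}$.

*Proof.* We use a Ky Fan type count of sign changes. Let $\varrho=c/k$. Consider boxes $\{(y,z):|y|\le\varrho,\ |z|\le\varrho\}$ in normal coordinates, centred at the points of a $\varrho/100$-net, with vertical axes taken from a fixed fine finite set of directions. There are at most $Ck^{n+1}$ boxes, and they have bounded overlap. Trivialize $L$ on each.

If $c$ is small, every $k$-flat hypersurface contains, in one of the boxes, the graph of a function $f:\{|y|\le\varrho\}\to(-\varrho,\varrho)$. So to each $O$ we can assign a box, such a function $f_O$, and a thin slab
$$P_O=\{|y|<\varrho,\ |z-f_O(y)|<\rho'\}$$
contained in both $O$ and the box. Enumerate $\mathcal O=\{O_1,O_2,\dots\}$ box by box, and within each box by increasing $f_O(0)$. Define odd continuous functions
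$$x_j(u)=\big(\delta-\mu_u(O_j)\big)_+\int_{P_{O_j}}u .$$

*Claim.* For small $\delta$ and $\varepsilon$, and $u\in\mathcal G$, the sequence $(x_j(u))$ is nonzero and has fewer than $l=\lceil C(k^{n+1}+k^nA)\rceil$ sign changes.

It suffices to check this along a subsequence of any sequence $\delta_i,\varepsilon_i\to0$, $u_i\in\mathcal G$. We may assume that $I=\{j:\mu_{u_i}(O_j)<\delta_i\}$ is a fixed nonempty set, and that $u_i\to u$ as in (Q4). For $j\in I$, the limit $u$ is constant, equal to $\pm1$, on $P_{O_j}$. This constant is eventually the sign of $x_j(u_i)$. The other $x_j(u_i)$ vanish.

Two slabs in the same box with opposite signs are disjoint. Their graphs are therefore ordered, in the order of the enumeration. So $m$ sign changes within a box force $m$ jumps of $u$ on almost every vertical segment. The jump set then has area at least $cm\varrho^n$ in that box.

The total area of the jump set is at most $A$. Hence there are at most $Ck^nA$ sign changes within boxes. Passing from one box to the next adds at most one. This proves the claim.

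For $u\in\mathcal G$ there is now a polynomial $Q$ of degree less than $l$ with $Q(j)x_j(u)>0$ whenever $x_j(u)\ne0$. So the odd map
$$u\mapsto\Big(\sum_jj^m\,x_j(u)\Big)_{0\le m<l}\in\mathbb R^l$$
does not vanish on $\mathcal G$. Thus $\operatorname{Ind}\mathcal G\le l\le CA^{1+n/3}$. ∎

Let $F(u)$ be the result of truncating $u$ to $[-1,1]$ and running the parabolic Allen–Cahn equation for time $T$. The map $F$ is odd and continuous, does not increase $E$, and fixes critical points. By (Q5) and the definition of a trap, for small $\varepsilon$,
$$F\big(\overline{\mathcal G}\cap\{E<A\}\big)\subset\mathcal G.\tag{6}$$

For $a<A$ define
$$Y(a)=\mathcal G\cup\{E<a\},\qquad c_p=\inf\{a:\operatorname{Ind}Y(a)>p\}.$$
For a large constant $C$, let $I_A$ be the set of integers $p$ with
$$CA^{1+n/3}\le p\le C^{-1}A^{n+1}.$$
When $A$ is large, $|I_A|\ge cA^{n+1}$. Lemmas 2.1 and 5.1, together with subadditivity, give
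$$c\,p^{1/(n+1)}\le c_p\le A/2\qquad(p\in I_A).\tag{7}$$

**Proposition 5.2.** *For $p\in I_A$ there is a critical point $u$ with $E(u)=c_p$, with $\mu_u(O)\ge\delta$ for all $O\in\mathcal O$, and with*
$$\operatorname{ind}u\le p\le\operatorname{ind}u+\operatorname{nul}u.\tag{8}$$

*Proof.* We localize the argument of Lazer–Solimini [LS]. Work in the Hilbert manifold $(\mathcal X\setminus\{0\})/\pm$ and write $e=c_p$. Let $\mathcal K$ be the compact, possibly empty, set of critical points at level $e$ outside $\mathcal G$. By (6), $\mathcal K\cap\overline{\mathcal G}=\emptyset$.

Suppose that no point of $\mathcal K$ satisfies (8). Failure of (8) is an open condition on the Hessian. Put $d=\operatorname{dist}(\cdot,\mathcal K)$. Choose $\tau>0$ such that $\{d\le3\tau\}$ misses $\overline{\mathcal G}$, and (8) fails on this set for all $C^2$-small perturbations of $E$. By the Palais–Smale condition there is $\theta>0$ such that, for all small $\gamma$,
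$$\|\nabla E\|\ge\theta\quad\text{on }\{\tau/2\le d\le3\tau,\ |E-e|\le3\gamma\}.\tag{9}$$

Suppose $E(u)<e+\gamma$ and $E(Fu)\ge e-\gamma$. Then the flow dissipates at most $2\gamma$. By parabolic compactness at fixed $\varepsilon$, $Fu$ is close to a critical point at level $e$ when $\gamma$ is small. Together with (6), this gives
$$F(Y(e+\gamma))\subset Y(e-\gamma)\cup\{d<\tau,\ |E-e|\le\gamma\}.\tag{10}$$
Fix such a $\gamma<\theta\tau/10$.

By the Marino–Prodi theorem [MP] there is a $C^2$-small perturbation $\tilde E$, with $|\tilde E-E|<\gamma/10$, whose critical points in $\{d\le3\tau,\ |\tilde E-e|\le2\gamma\}$ are nondegenerate. They are finite in number, they lie in $\{d<\tau\}$, and none has index $p$. Choose $a\in(e-0.9\gamma,e-0.6\gamma)$ and $b\in(e+1.1\gamma,e+2\gamma)$ different from their critical values.

Let $R$ be the part above level $e-2\gamma$ of the forward orbit of $\{d<\tau,\ \tilde E<b\}$ under the flow of $-\nabla\tilde E$. This set is open. By (9) it lies in $\{d<2\tau\}$. Trajectories leave $R$ only through the bottom level. Morse theory therefore gives
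$$H_p\big(R,\ R\cap\{\tilde E<a\}\big)=0.\tag{11}$$

By the definition of $e$, there is a $p$-cycle in $Y(e+\gamma)$ on which $\xi^p$ is nonzero. Its image $\zeta$ under $F$ has the same property, and lies in $Y(e-\gamma)\cup R$ by (10). Subdivide to write $\zeta=\zeta_1+\zeta_2$, with $\zeta_1$ in $Y(e-\gamma)$ and $\zeta_2$ in $R$.

Since $R$ misses $\mathcal G$, the chain $\partial\zeta_2$ lies in $R\cap\{\tilde E<a\}$. By (11), $\zeta$ is homologous to a cycle in $Y(e-\gamma/2)$. This contradicts the definition of $e$. ∎

Letting $\varepsilon\to0$ and using (Q6) and (7), we obtain the following.

**Corollary 5.3.** *For $p\in I_A$, every subsequential limit of $c_p$ as $\varepsilon\to0$ is the mass of a minimal cycle of class $\alpha$ and index at most $p$ that meets every $\overline O$. This cycle is a limit of critical points satisfying* (8).

## 6. Proofs of Theorems A and C

### Proof of Theorem A

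Let $\mathcal F$ be the set of hypersurfaces described in the theorem, and suppose it is finite. Choose a small ball $D$ and a smooth $\chi\ge0$ such that $\chi=1$ on $D$ and $\operatorname{spt}\chi$ misses every element of $\mathcal F$. Put $g_s=e^{2s\chi}g$.

Fix a large $A$. Let $\mathcal O=\mathcal O(g,A)$ and $P=\max I_A$. Call a minimal cycle *eligible* if it has class $\alpha$, mass at most $A$ and index at most $P$, and meets every $\overline O$.

*Claim.* For all small $s\ge0$, every eligible $g_s$-minimal cycle equals $m\Sigma$ for some $\Sigma\in\mathcal F$.

For $s=0$ this follows from Proposition 4.2(c). Indeed, if $\alpha\ne0$, then $m[\Sigma]=\alpha$ forces $[\Sigma]=\alpha$, so $\Sigma$ does not separate and is one-sided.

Now let $s_i\to0$ and let $V_i$ be eligible for $g_{s_i}$. By (Q1) and Proposition 4.2(c), a subsequence converges to $m\Sigma$ with $\Sigma\in\mathcal F$. So $V_i$ eventually misses $\operatorname{spt}\chi$ and is $g$-minimal. The case $s=0$ applies to it, and the claim follows.

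Choose $s_0>0$ such that, for $0\le s\le s_0$, the claim holds and $\mathcal O$ is a trap for $g_s$. Apply §5 to the finitely many metrics $g_{s_p}$, where $s_p=ps_0/P$, using common values of $\delta$ and $\varepsilon$. A subscript $s$ will indicate the metric.

By (1) there is $\kappa>0$ such that $\mathcal Z=\{E_0<A,\ \mu_u(D)<\kappa\}$ has index at most one for small $\varepsilon$. Here $\mu_u$ is computed with $g$. For $s<s'$ the energy density increases pointwise, so
$$\mathcal G_{s'}\subset\mathcal G_s,\qquad E_{s'}(u)\ge E_s(u)+(s'-s)\mu_u(D).$$
Hence $Y_{s'}(a)\subset Y_s\big(a-\kappa(s'-s)\big)\cup\mathcal Z$. Subadditivity gives
$$c_{p+1}(g_{s_{p+1}})\ge c_p(g_{s_p})+\kappa s_0/P\qquad(p,\,p+1\in I_A).$$

Let $\varepsilon\to0$ along a subsequence. We obtain $|I_A|\ge cA^{n+1}$ distinct limits in $(0,A]$. By Corollary 5.3 and the claim, each has the form $m|\Sigma|$ with $\Sigma\in\mathcal F$. As in [MN], there are only $O(A)$ such numbers. This is a contradiction for large $A$. ∎

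### Proof of Theorem C

Suppose that all hypersurfaces in Theorem A have area at most $a$. Let $\mathcal F$ now be the set of expanding $S$ with $\hat S$ stable and $|S|\le a$. It is finite by §3.

Repeat the preceding proof with two further conditions for eligibility: the mass is at least $2a$, and every component $\Sigma_j$ of multiplicity at least two has $\hat\Sigma_j$ stable. For large $A$ the cycles of Corollary 5.3 satisfy both, by (7) and (MO).

Only the claim needs checking. A limit of eligible $g_{s_i}$-cycles $V_i$, with $s_i\to0$, is $m\Sigma$, where $\Sigma$ is expanding and is as in Theorem A. So $|\Sigma|\le a$ and $m\ge2$.

If the supports converge with several sheets, then $\hat\Sigma$ is stable by (Q1). Otherwise $V_i=m\Sigma_i$, with $\hat\Sigma_i$ stable and $\Sigma_i\to\Sigma$ smoothly, so $\hat\Sigma$ is again stable. Hence $\Sigma\in\mathcal F$. Constant sequences give the claim for $s=0$, and the claim for small $s$ follows as before. ∎

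## 7. Proof of Theorem B

Now $n=2$. We approximate $g$ by bumpy metrics. The following lemma prevents multiplicity from appearing in the limit.

**Lemma 7.1.** *Let $g_i\to g$ and $S_i\to S$ smoothly, where $S_i$ is connected and $g_i$-minimal, and $\hat S_i$ is stable. Let $\Gamma_i$ be connected $g_i$-minimal surfaces of bounded area that converge to $S$ in the Hausdorff sense. If $\Gamma_i\cap S_i\ne\emptyset$ for all $i$, then $\Gamma_i=S_i$ for large $i$.*

*Proof.* Let $z$ be the parameter of the canonical foliation around $\hat S_i$, and let $H=h(z)\phi$ be the mean curvature of its leaves. These foliations are uniformly smooth in $i$. By (2) and stability,
$$zH\ge-C|z|^3 .$$

Let $\Gamma$ be a component of the preimage of $\Gamma_i$ in the tube, and put $\ell=\max_\Gamma|z|$. Then $\ell\to0$. Suppose that $\ell>0$ along a subsequence.

Let $X=\nabla z/|\nabla z|^2$, and let $\vartheta$ be the angle between $\Gamma$ and the leaves. The flow of $X$ preserves both the foliation and its normal direction. So $\mathcal L_Xg_i$ has no mixed tangential-normal component, and
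$$\operatorname{div}_\Gamma X=|X|H+O(\sin^2\vartheta).$$
Since $\Gamma$ is closed and minimal,
$$0=\int_\Gamma\operatorname{div}_\Gamma(zX)=\int_\Gamma\Big((1+O(\ell))\sin^2\vartheta+|X|\,zH\Big).$$
It follows that
$$\int_\Gamma|\nabla^\Gamma z|^2\le C\ell^3.\tag{12}$$

By the Michael–Simon inequality there is $a_0>0$ such that $\|f\|_{L^2}\le C\|\nabla f\|_{L^1}$ on $\Gamma$ whenever $|\{f\ne0\}|\le a_0$. Applying this to $f=\psi^4$ and using Hölder's inequality gives
$$\|\psi\|_{L^8}\le C\|\nabla\psi\|_{L^2}\qquad\text{if }|\{\psi\ne0\}|\le a_0.\tag{13}$$

The surface $\Gamma$ is connected and meets $\{z=0\}$. So $z(\Gamma)$ contains an interval of length $\ell$. Divide this interval into $J$ equal open subintervals, where $J$ is fixed and $|\Gamma|/J\le a_0$. One subinterval has a preimage of area at most $a_0$.

Let $\psi$ be a $C/\ell$-Lipschitz function of $z$ that vanishes outside this subinterval and equals $1$ on its middle third. Then $\psi=1$ on a ball of radius $c\ell$ centred on $\Gamma$. Monotonicity gives $|\{\psi=1\}|\ge c\ell^2$. Now (12) and (13) give $c\ell^{1/4}\le C\ell^{1/2}$, which is impossible as $\ell\to0$. ∎

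### Proof of Theorem B

Given a large $p$, choose $A$ comparable to $p^{1/3}$ with $p\in I_A$. Let $S^1,\dots,S^r$ be the finitely many expanding surfaces of area at most $A$ for which $\hat S^j$ is stable.

**The approximating metrics.** Choose smooth functions $\chi_j\ge0$ that vanish exactly on $S^j$ and equal $\operatorname{dist}(\cdot,S^j)^2$ near it. Put $\chi=\prod_j\chi_j$. Along each $S^j$, the function $\chi$ and its gradient vanish. Its second normal derivative is nonnegative and not identically zero there.

So for $s>0$ each $S^j$ is minimal for $e^{2s\chi}g$, and $\hat S^j$ is strictly stable. Strictly stable surfaces persist under small changes of metric. Bumpy metrics, for which all closed immersed minimal surfaces are nondegenerate, are dense [Wh2]. We thus obtain bumpy metrics $g_i\to g$ and $g_i$-minimal surfaces $S_i^j\to S^j$ with $\hat S^j_i$ stable.

**Min-max for $g_i$.** For large $i$, Proposition 4.2 shows that
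$$\mathcal O(g,A)\cup\mathcal O(g_i,A)$$
is a trap for $(g_i,A)$ to which §5 applies. Corollary 5.3 and Proposition 4.2(c), applied to $g_i$, give a cycle $m_i\Gamma_i$ of class $\alpha$. The surface $\Gamma_i$ is Frankel and expanding for $g_i$.

If $m_i\ge2$, then $\hat\Gamma_i$ is stable by (Q7), and strictly stable by bumpiness. By (ii), this contradicts the fact that $\Gamma_i$ is expanding. So $m_i=1$. By (7), (8), (Q6) and (Q7),
$$cp^{1/3}\le|\Gamma_i|\le A/2,\qquad\operatorname{ind}\Gamma_i=p.$$

**The limit.** By (Q1), a subsequence of $\Gamma_i$ converges to a $g$-minimal cycle. This cycle meets $\overline O$ for every $O\in\mathcal O(g,A)$. By Proposition 4.2(c) it equals $m\Sigma$, with $\Sigma$ Frankel and expanding.

Suppose $m\ge2$. Then $\hat\Sigma$ is stable by (Q1), so $\Sigma=S^j$ for some $j$. Since $\Gamma_i$ is Frankel for $g_i$, it meets $S^j_i$. Lemma 7.1 gives $\Gamma_i=S^j_i$ for large $i$, which contradicts $m\ge2$.

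Therefore $m=1$ and the convergence is smooth. The surface $\Sigma_p=\Sigma$ has class $\alpha$, satisfies the area bounds, and has $\operatorname{ind}\Sigma_p\le p\le\operatorname{ind}\Sigma_p+\operatorname{nul}\Sigma_p$.

**Topology and index.** Connected minimal surfaces in $M$ satisfy
$$\operatorname{ind}\Sigma+\operatorname{nul}\Sigma\le C\big(|\Sigma|+b_1(\Sigma)\big),\qquad b_1(\Sigma)\le C|\Sigma|\,(1+\operatorname{ind}\Sigma).$$
The first inequality is due to Ejiri–Micallef [EM], applied to the orientable cover if necessary. The second is due to Song [So2]. Since $|\Sigma_p|\le Cp^{1/3}$, they give $b_1(\Sigma_p)\ge p/C$ and $\operatorname{ind}\Sigma_p\ge p^{2/3}/C$ for large $p$. ∎
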